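\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\title{The growth of the length spectrum of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the lengths of the periodic orbits of the Teichm\"uller flow in
genus $g$ without multiplicities, that is, we count distinct
pseudo-Anosov stretch factors. We show that their exponential growth rate
is at least $6g-14\sqrt g-O(1)$. As $g\to\infty$ it is therefore asymptotic
to the growth rate $6g-6$ of the periodic orbits themselves. The same holds
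for the number fields generated by the stretch factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$. Periodic orbits
of the \emph{Teichm\"uller flow} on the moduli space of area one quadratic
differentials on $S$ correspond to conjugacy classes of pseudo-Anosov
mapping classes. The length of an orbit is the logarithm of the
\emph{stretch factor} of the mapping class. Hamenst\"adt \cite{H13} showed
that the periodic orbits equidistribute towards the Lebesgue measure. By work of
Eskin and Mirzakhani \cite{EM11}, the number of periodic orbits of length
at most $R$ is asymptotic to $e^{hR}/hR$, where $h=6g-6$. The corresponding
count for strata is due to Eskin, Mirzakhani and Rafi \cite{EMR19}.

These results do not tell how many different lengths occur. Let
\[D_g(R)\]
be the number of real numbers $\lambda\leq e^R$ which are the stretch factor
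of some pseudo-Anosov mapping class of $S$. The set of stretch factors and
its multiplicities are among the topics of Farb's problem list \cite{F06}; see
\cite{RZ26} for a recent survey. Multiplicities can be very large. For the
torus, about $e^{2R}/2R$ periodic orbits share about $e^R$ lengths. For the
sphere with five punctures, about $e^{4R}/4R$ orbits share $O(e^{3R})$
lengths, because there are no more reciprocal integral polynomials of degree
four with roots bounded by $e^R$. Baik, Rafiqi and Wu \cite{BRW19} compared
such counts in higher genus and found that for large $g$ there are far
more polynomials than orbits. This removes the obvious reason for
coincidences of lengths, but it gives no lower bound for $D_g(R)$.

Our aim is to determine the growth rate of $D_g(R)$ up to an error of lower
order in the genus.

\begin{theo}
There is a number $C_0>0$ such that for every $g\geq 2$ we have
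\[6g-14\sqrt g-C_0\leq \liminf_{R\to\infty}\frac1R\log D_g(R)\leq
\limsup_{R\to\infty}\frac1R\log D_g(R)\leq 6g-6.\]
\end{theo}

The upper bound is contained in \cite{EM11}. To our knowledge, no lower bound
which is asymptotic to $6g$ was known. An explicit version is
Theorem \ref{main}. The stretch factors we construct have the maximal
algebraic degree $6g-6$, and we obtain the following strengthening.

\begin{coro}
The number of isomorphism classes of fields $\mathbb Q(\lambda)$ of degree
$6g-6$, where $\lambda\leq e^R$ is a stretch factor in genus $g$, has
exponential growth rate at least $6g-14\sqrt g-C_0$. In particular, the lower
bound of the theorem is attained by lengths no two of which have a rational
ratio.
\end{coro}

We do not determine the exact growth rate for any fixed $g$. We expect it
to be $6g-6$ for large $g$. However, the orbits we use form an exponentially
small proportion of all periodic orbits, and our argument says nothing about the
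multiplicity of the length of a typical one.

A stretch factor of degree $6g-6$ determines the characteristic polynomial
of a train track matrix. The difficulty is that this polynomial has only
$3g-3$ free coefficients, whereas the matrix varies in a group of dimension
about $18g^2$. We let the mapping class vary on a subsurface of genus
$s\approx\sqrt g/4$. Its matrix $A$ then has fewer entries than there are
coefficients. We compose it with a rotation which needs about $g/s$
steps to bring the subsurface back, so that the stretch factor is roughly
$\Vert A\Vert^{s/g}$. By \cite{H13} there are about $L^{6s-2}$ choices for $A$
of norm at most $L$, which accounts for the exponent. The main point is that
after a small correction, the characteristic polynomial of the
composition determines $A$ up to bounded ambiguity.

The use of a rotation to lower the stretch factor goes back to Penner
\cite{P91}. Twist parameters were used by Strenner \cite{S17} to produce
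stretch factors of degree $6g-6$, and Lanneau and Liechti \cite{LL}
combined them with Hilbert's irreducibility theorem. The computation in
Section 4 uses transfer functions as in linear control theory.

Section 2 turns periodic orbits into train track matrices. In Section 3 we
construct a train track on $S$ with a rotational symmetry. Section 4 is linear
algebra and shows how to recover a matrix from a characteristic polynomial.
The theorem and the corollary are proved in Section 5.

\section{Train tracks and periodic orbits}

Let $F$ be an oriented surface of genus $\gamma$ with $\nu\in\{0,2\}$
punctures and $h(F)=6\gamma-6+2\nu\geq 4$. Our reference for train tracks is
\cite{PH92}. A train track $\tau$ on $F$ is \emph{complete} if it is
recurrent and transversely recurrent and if its complementary regions are
trigons and once punctured monogons. We allow switches of any valence.
Combing them into trivalent switches does not affect what follows.

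Let $V(\tau)$ be the vector space of real weights on the branches of $\tau$
which satisfy the switch conditions, and let $V_+(\tau)$ be the cone of
nonnegative weights. For a complete train track $\tau$ we use the following
facts from Chapters 2 and 3 of \cite{PH92}.
\begin{enumerate}
\item[a)] $V(\tau)$ has dimension $h(F)$. The cone $V_+(\tau)$ has nonempty
interior, and it is a chart for the piecewise integral linear structure of
the space $\mathcal{ML}$ of measured laminations.
\item[b)] $V(\tau)$ is equipped with the nondegenerate \emph{Thurston form}
$\omega$. This skew form is a sum over the switches of determinants of
weights of incident branches. Hence it restricts to the Thurston form of any
subtrack, and vectors with disjoint supports are orthogonal.
\item[c)] If $\varphi$ is a mapping class such that $\varphi(\tau)$ is carried by
$\tau$, written $\varphi(\tau)\prec\tau$, then the action of $\varphi$ on
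$V_+(\tau)$ is the restriction of a map $\varphi_*\in\Sp(V(\tau))$.
This map is induced by a nonnegative integral incidence matrix. In particular
it preserves the lattice of integral weights.
\end{enumerate}
Denote by $\Gamma(\tau)$ the semigroup of all mapping classes $\varphi$ which fix
each puncture and satisfy $\varphi(\tau)\prec\tau$. We fix a norm on each
vector space that occurs.

The main result of \cite{H13}, applied to the principal stratum, has the
following immediate consequence.

\begin{theorem}\label{bowen}
For every nonempty open subset $B$ of the principal stratum in the moduli
space of area one quadratic differentials on $F$ there is a number $c>0$ such
that for all large $R$, at least $ce^{h(F)R}/R$ periodic orbits of length at
most $R$ meet $B$.
\end{theorem}

We translate this into a statement about matrices.

\begin{lemma}\label{count}
Let $\tau$ be a complete train track on $F$.
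\begin{enumerate}
\item There is a number $c>0$ such that for all large $L$, the set
$\{\varphi_*\mid\varphi\in\Gamma(\tau)\}$ contains at least $cL^{h(F)}/\log L$
elements of norm at most $L$.
\item The attracting measured laminations of the pseudo-Anosov elements of
$\Gamma(\tau)$ are dense in a nonempty open subcone of $V_+(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that $\tau$ is trivalent. Choose a positive transverse measure $\mu_0$
and a positive tangential measure $\ell_0$ on $\tau$. After dragging each
switch slightly into its large half-branch, $\ell_0$ satisfies the strict
triangle inequalities in every trigon. Glue rectangles of width $\mu_0(b)$ and
height $\ell_0(b)$, one for each branch $b$, to a tie neighborhood of $\tau$,
and zip up the complementary regions. After scaling $\ell_0$ we obtain an area one
differential $q_0$ in the principal stratum (see Section 3.4 of \cite{PH92}
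and Section 4.2 of \cite{H13}).

The track $\tau$ is recovered from $q_0$ as follows. Slit the surface along an
initial segment of each vertical separatrix, and collapse each horizontal
arc of the complement to a point. All the slits have positive length. This
description is stable under perturbation. Thus $q_0$ has a neighborhood $B$
such that for $q\in B$, slits of the same lengths yield $\tau$ again, and
the weights $\mu(q)$ of the vertical foliation of $q$ are close to $\mu_0$.

Suppose that $q\in B$ projects to a periodic orbit of length $R$. Then $q$
has an affine automorphism $\varphi$ which stretches the vertical leaves by $e^R$.
It permutes the vertical separatrices. If $R$ exceeds a fixed constant, then
the union of the images of the slits contains the original slits. The track
$\varphi(\tau)$ is obtained from these longer slits, so its ties are subarcs of
the ties of $\tau$, and $\varphi(\tau)\prec\tau$. The incidence matrix has the
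eigenvector $\mu(q)$ with eigenvalue $e^R$. As the matrix is nonnegative and
the entries of $\mu(q)$ are uniformly comparable, $\Vert\varphi_*\Vert\leq Ce^R$
for a constant $C$.

Different periodic orbits give different mapping classes. If
$\varphi_*=\varphi_*'$, then $\varphi^{-1}\varphi'$ fixes an open subset of
$\mathcal{ML}$ pointwise. This set contains a filling system of weighted
curves, so $\varphi^{-1}\varphi'$ lies in a fixed finite group. If some of the
classes $\varphi$ exchange the punctures, compose these with a fixed one
among them. Now (1) follows from Theorem \ref{bowen}.

For (2), apply Theorem \ref{bowen} to open subsets of $B$ and replace $\varphi$
by $\varphi^2$.
\end{proof}

A \emph{transvection along} a vector $v\ne0$ is a map
$u\mapsto u+t\omega(v,u)v$ with $t\neq0$. The next lemma is a case of the
known Zariski density of Rauzy--Veech groups (see \cite{BDGGS}). In
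our situation it has a short proof.

\begin{lemma}\label{dense}
Let $\tau$ be complete. Assume that some element of $\Gamma(\tau)$ acts as a
transvection along a simple closed curve $a\in V_+(\tau)$. Then
$\{\varphi_*\mid\varphi\in\Gamma(\tau)\}$ is Zariski dense in $\Sp(V(\tau))$.
\end{lemma}
\begin{proof}
The Zariski closure $\mathbf G$ of the semigroup is a group. The vectors $v$ such that
$\mathbf G$ contains all the maps $u\mapsto u+t\omega(v,u)v$ form a Zariski closed
$\mathbf G$-invariant cone which contains $a$. If $\varphi\in\Gamma(\tau)$ is
pseudo-Anosov, then $\varphi_*^j a$ converges projectively to the attracting
lamination of $\varphi$. By Lemma \ref{count}, the cone contains an open set, so it is
all of $V(\tau)$. Transvections generate the symplectic group.
\end{proof}

The following lemma is how we recognize pseudo-Anosov classes.

\begin{lemma}\label{pa}
Let $\tau$ be complete and let $f\in\Gamma(\tau)$. If the characteristic
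polynomial of $f_*$ is irreducible over $\mathbb Q$, then $f$ is
pseudo-Anosov, and its stretch factor is a root of this polynomial, equal to the
spectral radius of $f_*$.
\end{lemma}
\begin{proof}
By the Perron--Frobenius theorem for cones, the spectral radius $\lambda$ of $f_*$ is an
eigenvalue with an eigenvector $\mu\in V_+(\tau)$. We have $\lambda\geq1$ since
$\det f_*=1$, and $\lambda\neq1$ by irreducibility. The Galois conjugates of the
line through $\mu$ span $V(\tau)\otimes\mathbb C$, so $\mu$ lies in no rational hyperplane.

If $f$ is not pseudo-Anosov, then a power of $f$ fixes an essential simple closed
curve $c$. Since $f$ scales $\mu$ by $\lambda>1$, the intersection number
$\iota(\mu,c)$ vanishes. But $\iota(\cdot,c)$ is piecewise rational
linear on $V_+(\tau)$ and does not vanish on any open set. Its zeros therefore lie in
finitely many rational hyperplanes, a contradiction. Thus $f$ is pseudo-Anosov,
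and $\mu$ is its attracting lamination.
\end{proof}

\section{A necklace}

Let $k=g-1\geq 4$. Write $S$ as a cyclic union of tori $S_j$
$(j\in\mathbb Z/k)$, each with two boundary circles. Let $\rho$ be a rotation
of order $k$ with $\rho(S_j)=S_{j+1}$. We call $a_j=S_{j-1}\cap S_j$ a
\emph{neck}. Cut $S_j$ along two curves $c_j,c_j'$ into two pairs of pants,
each of which is bounded by $c_j$, $c_j'$ and a neck.

We use a standard train track for this pants decomposition in the sense of
Section 2.6 of \cite{PH92}. In each pair of pants take the model which consists of
\begin{itemize}
\item a branch from $c_j$ to $c_j'$,
\item a loop based at $c_j$ which encircles the neck, and
\item a branch which leaves the neck and ends in the cusp of this loop.
\end{itemize}
Near each pants curve take the standard connector which carries this curve.
All choices are made $\rho$-equivariantly. The result is a complete
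$\rho$-invariant train track $\sigma$ on $S$. Put $V=V(\sigma)$.

Each neck $a_j$ is a closed trainpath of $\sigma$ to which one branch is
attached from either side. The Dehn twist about $a_j$ in the direction of the
connector belongs to $\Gamma(\sigma)$. It adds to a vector the multiple of
$a_j$ given by the weight of these two branches. Being symplectic, it acts as a
transvection along $a_j$.

Let $I\subset\mathbb Z/k$ be an interval with $|I|<k$. The interior $F_I$ of
$\bigcup_{j\in I}S_j$ is a surface of genus $|I|$ with two punctures. Let $\sigma_I$ be
the part of $\sigma$ in $F_I$, with the two branches which lead to the boundary
necks removed. This is a complete standard train track on $F_I$. Each removed
branch ends in the cusp of one of its two punctured monogons. By a) and b),
\[V_I=V(\sigma_I)\subset V\]
is a nondegenerate subspace of dimension $6|I|-2$. For a nondegenerate
subspace $U\subset V$ we regard $\Sp(U)$ as the subgroup of $\Sp(V)$ which acts
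trivially on $U^\perp$. Put
\[\Gamma_I=\{\varphi_*\mid\varphi\in\Gamma(\sigma_I)\}\subset\Sp(V_I)\subset \Sp(V).\]

\begin{lemma}\label{extend}
Every element of $\Gamma_I$ equals $f_*$ for some $f\in\Gamma(\sigma)$. If
$|I|\geq2$, then $\Gamma_I$ is Zariski dense in $\Sp(V_I)$.
\end{lemma}
\begin{proof}
Let $\varphi\in\Gamma(\sigma_I)$. Isotope $\varphi(\sigma_I)$ into a tie
neighborhood $N$ of $\sigma_I$, transverse to the ties. All complementary regions of
$N$ and of $\varphi(\sigma_I)$ have index $-1/2$. Hence each region of
$\varphi(\sigma_I)$ contains exactly one region of $N$.

Fix a puncture and let $P\subset P'$ be the monogons of $N$ and of
$\varphi(\sigma_I)$ which contain it. The strip between the two strands of
$\varphi(\sigma_I)$ adjacent to the cusp of $P$ meets no other cusp of $N$, so it
ends at the cusp of $P'$. Let $e$ be the branch of $\sigma$ which joins the
boundary neck to the cusp of $P$. Prolong $e$ through this strip, transverse to
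the ties. Do the same at the other puncture. Together with $\varphi(\sigma_I)$ and the
unchanged rest of $\sigma$, the prolonged branches form a train track $\sigma'\prec\sigma$.

The prolonged branch is a spanning arc of the annulus between the neck and
$\partial P'$. Thus $\varphi$ has a representative which is the identity near the
boundary necks and maps $e$ to this arc. Its extension $f$ by the identity
satisfies $f(\sigma)=\sigma'$.

The map $f_*$ equals $\varphi_*$ on $V_I$ and does not change the weights of the
branches outside $\sigma_I$. Hence $(f_*-1)V\subset V_I$. Since $f_*$ is symplectic,
it preserves $V_I^\perp$, and so $(f_*-1)V_I^\perp\subset V_I\cap V_I^\perp=0$.
This shows the first statement. The second follows from Lemma \ref{dense},
applied to the twist about a neck in $F_I$.
\end{proof}

The subspaces $V_I$ fit into an orthogonal decomposition of $V$.

\begin{lemma}\label{blocks}
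There is an orthogonal decomposition $V=\bigoplus_{j\in\mathbb Z/k}U_j$ into
six-dimensional subspaces with $\rho_*U_j=U_{j+1}$ and $a_j\in U_j$, such that for
every interval $I=[i,j]$ with $|I|<k$,
\[U_{i+2}\oplus\dots\oplus U_j\subset V_I\subset U_i\oplus\dots\oplus U_j.\]
\end{lemma}
\begin{proof}
The four-dimensional spaces $V_j=V_{\{j\}}$ are nondegenerate. They are orthogonal to
each other and to all the necks, by disjointness of supports. The orthogonal complement of
$V_{j-1}\oplus V_j$ in the ten-dimensional space $V_{[j-1,j]}$ is a symplectic
plane which contains $a_j$. Choose $b_j$ in this plane with $\omega(a_j,b_j)=1$
and $\rho_*b_j=b_{j+1}$.

Looking at supports once more, $b_j$ is orthogonal to every $V_l$, to $a_l$ for
$l\neq j$, and to $b_l$ for $l\neq j\pm1$. The number $c=\omega(b_j,b_{j+1})$ does not
depend on $j$. The vectors $b_j'=b_j+ca_{j-1}$ are then mutually orthogonal,
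and $\omega(a_l,b_j')=\delta_{lj}$. Put $U_j=V_j\oplus\langle a_j,b'_j\rangle$. These
spaces are nondegenerate and mutually orthogonal, and they span $V$ since
$\dim V=6k$.

By counting dimensions, $V_{[i,j]}$ is spanned by the spaces $V_l$ with $i\leq l\leq j$ and
the vectors $a_l,b_l$ with $i<l\leq j$. Both inclusions follow.
\end{proof}

\section{Characteristic polynomials}

In this section $V=\bigoplus_{i\in\mathbb Z/n}\Pi_i$ is an orthogonal sum of real
symplectic planes, and $\Sigma\in\Sp(V)$ satisfies $\Sigma\Pi_i=\Pi_{i+\kappa}$ for an
integer $\kappa\geq1$. We assume that
\begin{equation}\label{size}
n\geq4\kappa^2+3\kappa .
\end{equation}
Put
\[W=\Pi_1\oplus\dots\oplus\Pi_{4\kappa},\qquad
E=\Pi_{3\kappa+1}\oplus\dots\oplus\Pi_{4\kappa}.\]
An endomorphism $X$ of $E$ is extended to $V$ by zero on $E^\perp$. An element
$A$ of the group $\operatorname{GL}(E)$ is extended by the identity.

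\begin{definition}
A map $M\in\operatorname{GL}(V)$ is \emph{separating} if $X=0$ is the only
$X\in\End(E)$ with $\tr(XM^l)=0$ for all $l\geq1$.
\end{definition}

By the Cayley--Hamilton theorem it suffices to consider $l\leq2n$. Thus being separating
is a Zariski open condition on $M$. Its use lies in the following observation.

\begin{lemma}\label{finite}
There is a number $C=C(n)$ with the following property. For every
$M'\in\operatorname{GL}(V)$ and every polynomial $\chi$ there are at most $C$
elements $A\in\operatorname{GL}(E)$ such that $AM'$ is separating and has
characteristic polynomial $\chi$.
\end{lemma}
\begin{proof}
The polynomial $\chi$ prescribes $\tr((AM')^l)$ for $1\leq l\leq2n$. These are
equations of degree at most $2n$ for the entries of $A$. The derivative of
$\tr((AM')^l)$ in the direction $XA$ is $l\tr(X(AM')^l)$. If $AM'$ is separating,
then the differential of the system at $A$ is injective, so $A$ is an isolated complex
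solution. By B\'ezout's theorem there are at most $(2n)^{4\kappa^2}$ isolated
solutions.
\end{proof}

We shall construct maps $M=H\Sigma$ with $H\in\Sp(W)$, and we first describe the freedom
we have. Let
\[p=\lfloor n/\kappa\rfloor-2,\]
so that $p>4\kappa$ by (\ref{size}). The planes $\Pi_{3\kappa+1},\dots,\Pi_n$ split into
$\kappa$ \emph{chains} $\Pi_i,\Pi_{i+\kappa},\Pi_{i+2\kappa},\dots$. Each chain begins in
$E$, ends with an index in $(n-\kappa,n]$, and consists of $p-1$ or $p$ planes.
Whatever $H$ is, $M$ maps each plane of a chain except the last one to the next plane.

Call $\Pi_1,\dots,\Pi_{3\kappa}$ the \emph{free} planes. The map $\Sigma$ sends the last planes of the
chains and the free planes onto $W$. Hence on the sum of these planes, $M$ can be
prescribed to be any symplectic isomorphism onto $W$.

The next proposition is the main step in the proof of the theorem.

\begin{proposition}\label{separating}
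There is an element $H\in\Sp(W)$ such that $H\Sigma$ is separating.
\end{proposition}
\begin{proof}
We begin with a map $M_0=H_0\Sigma$, $H_0\in\Sp(W)$, which permutes the planes. Close up each chain to
a cycle of exactly $p$ planes, inserting one free plane if necessary. At least
$2\kappa$ free planes are left over, and we let $M_0$ preserve each of them. Let $K$ be the
sum of $2\kappa$ of these planes. We can arrange the following.
\begin{itemize}
\item $J=M_0^p|_E$ has an eigenbasis $e_\alpha$ $(1\leq\alpha\leq2\kappa)$ with
distinct positive eigenvalues $\theta_\alpha$.
\item $\Delta=M_0|_K$ has a symplectic eigenbasis $\xi_\beta,\eta_\beta$
$(1\leq\beta\leq2\kappa)$, where $\omega(\xi_\beta,\eta_\beta)=1$, with positive eigenvalues
$\gamma_\beta,\gamma_\beta^{-1}$.
\item The $4\kappa$ numbers $\gamma_\beta^{\pm1}$ are distinct, and none of their $p$-th
powers equals any $\theta_\alpha$.
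\end{itemize}

Next we couple $E$ and $K$. Let $e_\alpha^*$ be the dual basis of $e_\alpha$ and let
$w=\sum_\alpha e_\alpha$. Define $B:E\to K$ by
\[Bv=\sum_\beta\bigl(e_\beta^*(v)\xi_\beta-\omega(w,v)\eta_\beta\bigr),\]
and define $B':K\to E$ by $\omega(B'\xi,v)=-\omega(\xi,Bv)$. Then $B'\xi_\beta=w$ for all $\beta$.
The endomorphism $\Xi$ of $E\oplus K$ with off-diagonal blocks $B,B'$ and
vanishing diagonal blocks lies in the symplectic Lie algebra. Put
\[G=\exp(\epsilon\Xi)=\begin{pmatrix}G_{11}&G_{12}\\G_{21}&G_{22}\end{pmatrix}
\in\Sp(E\oplus K),\qquad M_\epsilon=GM_0 .\]
Since $GH_0\in\Sp(W)$, it suffices to show that $M_\epsilon$ is separating for some
$\epsilon>0$.

Let $v\in E$ and let $x_l\in E$, $y_l\in K$ be the components of $M_\epsilon^lv$. Put
$x_l=0$ for $l<0$. A vector in $E$ returns to $E$ after $p$ steps of $M_0$, and $G$ does
not act on it in between. Thus
\[(x_l,y_l)=G(Jx_{l-p},\Delta y_{l-1})\qquad(l\geq1).\]
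Pass to generating functions in $z^{-1}$, with $|z|$ large, and eliminate $y$. This gives
\[\sum_{l\geq0}x_lz^{-l}=z^p\bigl(z^p-P_\epsilon(z)J\bigr)^{-1}v,\qquad
P_\epsilon(z)=G_{11}+G_{12}\Delta(z-G_{22}\Delta)^{-1}G_{21}.\]
We have $P_\epsilon(z)=1+\epsilon^2N(z)+O(\epsilon^4)$, where
\[N(z)=\tfrac12B'B+B'\Delta(z-\Delta)^{-1}B .\]
The rational matrix function $N$ is regular at infinity. Its only possible poles are
simple poles at the $4\kappa$ points $\gamma_\beta^{\pm1}$. For the entries with respect
to the basis $e_\alpha$ we find
\begin{equation}\label{residue}
\operatorname{Res}_{z=\gamma_\beta}N_{\alpha\alpha'}(z)=\gamma_\beta\,\delta_{\alpha'\beta}.
\end{equation}
Writing $Q(z)=(z^p-J)^{-1}$, we obtain for $X\in\End(E)$ that
\begin{equation}\label{expansion}
\sum_{l\geq1}\tr(XM_\epsilon^l)z^{-l}=
\tr(XJQ(z))+\epsilon^2z^p\tr\bigl(XQ(z)N(z)JQ(z)\bigr)+O(\epsilon^4\Vert X\Vert).
\end{equation}

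Suppose that no $M_\epsilon$ is separating. Then there are elements $X_\epsilon$ of norm one
for which (\ref{expansion}) vanishes identically. Along a sequence $\epsilon\to0$
they converge to some $X\neq0$. The first term gives
$\sum_\alpha\theta_\alpha X_{\alpha\alpha}/(z^p-\theta_\alpha)=0$, and hence
\[X_{\alpha\alpha}=0\quad\text{for all }\alpha.\]
Now let $\zeta^p=1$. The first term of (\ref{expansion}) takes the same value at $z$ and at $\zeta z$.
Subtract the two equations for $X_\epsilon$, divide by $\epsilon^2$ and let $\epsilon\to0$.
We conclude that the rational function
\[\Psi(z)=\tr\bigl(XQ(z)N(z)JQ(z)\bigr)=
\sum_{\alpha\neq\beta}\frac{X_{\beta\alpha}N_{\alpha\beta}(z)\theta_\beta}
{(z^p-\theta_\alpha)(z^p-\theta_\beta)}\]
satisfies $\Psi(\zeta z)=\Psi(z)$.

Fix $\alpha$. At a point $z$ with $z^p=\theta_\alpha$, the function
$(z^p-\theta_\alpha)\Psi(z)$ takes the value
\[r_\alpha(z)=\sum_{\beta\neq\alpha}
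\frac{\theta_\beta X_{\beta\alpha}N_{\alpha\beta}(z)+
\theta_\alpha X_{\alpha\beta}N_{\beta\alpha}(z)}{\theta_\alpha-\theta_\beta}.\]
So the rational function $r_\alpha$ takes the same value at $p$ different points.
Its degree is at most $4\kappa<p$, and therefore it is constant. On the other hand, by
(\ref{residue}) its residue at $\gamma_\beta$ for $\beta\neq\alpha$ equals
\[\gamma_\beta\theta_\beta X_{\beta\alpha}/(\theta_\alpha-\theta_\beta).\]
Thus $X_{\beta\alpha}=0$ for all $\beta\ne\alpha$. This shows that $X=0$, a contradiction.
\end{proof}

The last two lemmas of this section serve to make characteristic polynomials
irreducible. A vector $v$ is \emph{cyclic} for $M$ if $v,Mv,\dots,M^{2n-1}v$ span $V$.
This is again a Zariski open condition on $M$.

\begin{lemma}\label{cyclic}
There is an element $H\in\Sp(W)$ such that every nonzero vector in any of the planes
$\Pi_i$ is cyclic for $H\Sigma$.
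\end{lemma}
\begin{proof}
Join all the chains and all the free planes to a single cycle of $n$ planes. We can
arrange that $(H\Sigma)^n$ acts on one of them, and hence on each of them, without
a real eigenvector. The span of the orbit of a nonzero vector in $\Pi_i$ then
contains $\Pi_i$, and so it contains all the planes.
\end{proof}

\begin{lemma}\label{pencil}
Let $v$ be cyclic for $M\in\Sp(V)$ and let $T$ be a transvection along $v$. Then
\[\det(x-MT^t)=\chi(x)+t\psi(x)\qquad(t\in\mathbb Z)\]
with coprime polynomials $\chi,\psi$.
\end{lemma}
\begin{proof}
The map $MT^t-M$ has rank one and is linear in $t$. So the formula holds with
$\chi(x)=\det(x-M)$ and with $\psi(x)$ a nonzero multiple of
$\omega(v,\operatorname{adj}(x-M)Mv)$.

Let $\mu$ be a root of $\chi$. As $M$ has a cyclic vector, $\mu-M$ has corank one. Hence
$\operatorname{adj}(\mu-M)=u\otimes\ell$ for a right eigenvector $u\neq0$ and a left
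eigenvector $\ell\neq0$. If $\ell(v)=0$, then $\ell(M^jv)=0$ for all $j$. If
$\omega(v,u)=0$, then $\omega(M^jv,u)=\mu^{-j}\omega(v,u)=0$ for all $j$. Both are
impossible. Therefore $\psi(\mu)$, which is a nonzero multiple of
$\mu\,\ell(v)\,\omega(v,u)$, does not vanish.
\end{proof}

\section{Proof of the theorem}

We need Hilbert's irreducibility theorem with a good dependence on the coefficients.
The following is a weak form of the main result of Walkowiak \cite{W05}.

\begin{theorem}\label{hilbert}
For every $d$ there is a number $C$ with the following property. Let
$P\in\mathbb Z[t,x]$ be irreducible over $\mathbb Q$ and of degree at most $d$. Assume that $P$ has
positive degree in $t$, degree at least two in $x$, and coefficients bounded in absolute value
by $\mathcal H\geq3$. Then for every $j\geq1$ there are $j$ positive integers
$t\leq(j+\log\mathcal H)^C$ for which $P(t,x)$ is irreducible in $\mathbb Q[x]$.
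\end{theorem}

The explicit version of our result is as follows.

\begin{theorem}\label{main}
Let $s\geq1$ be an integer with $12s^2+3s\leq g-1$, and put
\[m=\Bigl\lfloor\frac{g-3}{s}\Bigr\rfloor-3 .\]
There is a number $C>0$ such that for all large $R$ there are at least
\[R^{-C}e^{(6s-2)mR}\]
distinct stretch factors $\lambda\leq e^R$ of pseudo-Anosov mapping classes in genus $g$
which have algebraic degree $6g-6$.
\end{theorem}
\begin{proof}
In this proof $C$ denotes constants which depend only on $g$, $s$ and the fixed choices.
We use the train track $\sigma$ of Section 3, with $k=g-1$.

Split each space $U_j$ of Lemma \ref{blocks} into three orthogonal symplectic planes
$\Pi_{3j-2},\Pi_{3j-1},\Pi_{3j}$. Do this $\rho$-equivariantly and in such a way that
$a_j$ lies in one of the planes. Put
\[n=3k,\qquad\kappa=3s,\qquad\Sigma=\rho_*^s .\]
Then (\ref{size}) holds, and we are in the setting of Section 4 with
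\[W=U_1\oplus\dots\oplus U_{4s},\qquad E=U_{3s+1}\oplus\dots\oplus U_{4s}.\]
Consider the intervals $Y=[3s+1,4s]$ and $Z=[-1,4s]$. By Lemma \ref{blocks},
\begin{equation}\label{inclusions}
V_Y\subset E\subset W\subset V_Z\subset U_{-1}\oplus\dots\oplus U_{4s}.
\end{equation}
Let $T\in\Gamma_Z$ be the transvection given by the twist about the neck $a_1$, and let
$v=\Sigma^{-1}a_1$. The vector $v$ lies in one of the planes $\Pi_i$.

Let $\mathcal U$ be the set of all $H\in\Sp(V_Z)$ such that $H\Sigma$ is separating and $v$ is
cyclic for $H\Sigma$. Each of these two Zariski open conditions holds for some element of
$\Sp(W)\subset\Sp(V_Z)$, by Proposition \ref{separating} and Lemma \ref{cyclic}. The
symplectic group is an irreducible variety, so $\mathcal U$ is Zariski open and nonempty.

By Lemma \ref{extend}, the semigroup $\Gamma_Z$ is Zariski dense in $\Sp(V_Z)$. Therefore the open
sets $\mathcal UG^{-1}$ $(G\in\Gamma_Z)$ cover $\Sp(V_Z)$. As the Zariski topology is Noetherian,
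there are finitely many elements $G_1,\dots,G_r\in\Gamma_Z$ such that
\begin{equation}\label{cover}
\text{for every }A\in\Sp(V_Z)\text{ there is some }i\text{ with }AG_i\in\mathcal U.
\end{equation}

Let $L$ be large and let $\mathcal A(L)$ be the set of all $A\in\Gamma_Y$ with
$\Vert A\Vert\leq L$. By Lemma \ref{count}, applied to $\sigma_Y$,
\begin{equation}\label{many}
|\mathcal A(L)|\geq L^{6s-2}/(C\log L).
\end{equation}
We associate a stretch factor to each $A\in\mathcal A(L)$. Choose $i$ as in (\ref{cover}), and
for an integer $t\geq0$ put
\[M_t=AG_iT^t\Sigma=(AG_i\Sigma)(\Sigma^{-1}T\Sigma)^t .\]
By Lemma \ref{extend}, $M_t=f_*$ for some $f\in\Gamma(\sigma)$. In particular the
characteristic polynomial of $M_t$ is integral.

The map $\Sigma^{-1}T\Sigma$ is a transvection along $v$. By Lemma \ref{pencil}, the
characteristic polynomial of $M_t$ equals $\chi(x)+t\psi(x)$ with coprime $\chi,\psi$.
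Since this expression is linear in $t$, it is irreducible in $\mathbb Q[t,x]$. Its coefficients are integers of absolute
value at most $CL^{2n}$.

The map $M_0$ is separating. So some maximal minor of the linear map
$X\mapsto(\tr(XM_t^l))_{l\leq2n}$ is a nonzero polynomial in $t$, of degree at most $C$.
Hence $M_t$ is separating for all but at most $C$ values of $t$. Theorem \ref{hilbert} now
provides an integer
\[1\leq t\leq(\log L)^C\]
such that $M=M_t$ is separating and has an irreducible characteristic polynomial. By
Lemma \ref{pa}, the spectral radius $\lambda(A)$ of $M$ is a stretch factor in genus $g$, and its
degree is $2n=6g-6$.

We claim that
\begin{equation}\label{small}
\lambda(A)\leq(\log L)^CL^{1/m}.
\end{equation}
To see this, put $G=G_iT^t$ and write $M=M'+M''$, where
\[M'=G\Sigma,\qquad M''=(A-1)G\Sigma .\]
By (\ref{inclusions}), the image of $M''$ is contained in $E$. Moreover both $G$ and $A$ are the
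identity on $U_{4s+1}\oplus\dots\oplus U_{k-2}$. This space contains $\Sigma^jE$ for
$1\leq j\leq m-1$, because $4s+(m-1)s\leq k-2$. It follows that
\[M''(M')^{j-1}M''=0\qquad(1\leq j\leq m-1).\]
In the expansion of $(M'+M'')^m$, all terms with two or more factors $M''$ therefore vanish.
Since $\Vert G\Vert\leq Ct$, we obtain $\lambda(A)^m\leq\Vert M^m\Vert\leq Ct^mL$. This is
(\ref{small}).

It remains to bound the fibres of the map $A\mapsto\lambda(A)$. The number $\lambda(A)$
determines the characteristic polynomial of $M$, which is its minimal polynomial. There are at
most $(\log L)^C$ possibilities for the pair $(i,t)$. For each of them, Lemma \ref{finite},
applied to $G_iT^t\Sigma$, leaves at most $C$ possibilities for $A$. By (\ref{many}), the
numbers $\lambda(A)$ take at least $L^{6s-2}/(\log L)^C$ distinct values.

Finally choose $L=e^{mR}/R^{C'}$ with $C'$ so large that the right hand side of (\ref{small}) is at most
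$e^R$ for all large $R$. The theorem follows.
\end{proof}

\begin{proof}[Proof of the theorem from the introduction]
The upper bound follows from \cite{EM11}. For $g\geq17$ take $s=\lfloor\sqrt{g-1}/4\rfloor$. Then
$s\geq1$ and $12s^2+3s\leq g-1$. Since $m\geq(g-2)/s-4$, we have
\[(6s-2)m\geq6g-4-\frac{2(g-2)}s-24s\geq6g-14\sqrt g-C_0\]
for a universal constant $C_0$. Now apply Theorem \ref{main}. For $g\leq16$ the lower bound is trivial
once $C_0$ is large enough.
\end{proof}

\begin{proof}[Proof of the corollary]
Again we may assume that $g\geq17$. The stretch factors $\lambda\leq e^R$ from Theorem \ref{main} are algebraic
units of degree $d=6g-6$, and all their conjugates have absolute value in $[e^{-R},e^R]$.

In any number field of degree $d$, the logarithmic embedding maps the units to a lattice of rank at most
$d-1$. By Northcott's theorem, the order of the kernel is bounded from above and the length of a nonzero
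lattice vector is bounded from below in terms of $d$ alone. Thus each field contains at most $CR^{d-1}$ of our
stretch factors. An isomorphism class of fields has at most $d$ members contained in $\mathbb R$.
This proves the first statement.

A stretch factor $\lambda$ is strictly larger in absolute value than its other conjugates. Hence
$\mathbb Q(\lambda^j)=\mathbb Q(\lambda)$ for all $j\geq1$. Two stretch factors whose logarithms have a rational
ratio therefore generate the same field, which gives the second statement.
\end{proof}

\end{document}
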